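\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\R}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Mel}{\mathcal{M}}
\newcommand{\Dcr}{\mathbf{D}_{\mathrm{crys}}}
\newcommand{\HIw}{\mathbf{H}^1_{\mathrm{Iw}}}
\newcommand{\dist}{\mathrm{dist}}

\title{Zeros of $p$-adic $L$-functions of modular forms of large weight.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the zeros of the $p$-adic $L$-functions of non-ordinary modular forms of fixed level and large weight $k$. We assume standard conditions on the residual representation, and that $v_p(a_p)$ lies in Gouv\^ea's interval $[0,\frac{k-1}{p+1}]$, at distance at least $C\log k$ from its ends. We first prove that the $p$-adic $L$-function of slope $h$ has $h+O(\log k)$ zeros in the disc $|s|\leqq 1$, that the sum of their distances to $\Zp$ is $O(\log k)$, and that they are equidistributed along $\Zp$. This is a Riemann--von Mangoldt formula together with an asymptotic Riemann hypothesis, in which $\Zp$ is the critical line. We then determine the distribution of the zeros on the rest of the weight space. The proofs rest on estimates, uniform in the Hodge--Tate weights, for Berger's $p$-adic differential equation, and on the interpolation of Kato's zeta elements in families.
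\end{abstract}

\maketitle
\pagestyle{plain}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}

\subsection{Introduction}
Let $p$ be an odd prime and let $f=\sum a_nq^n$ be a normalized newform of weight $k\geqq 2$, level prime to $p$ and character $\epsilon$. Let $\alpha,\beta$ be the roots of $X^2-a_pX+\epsilon(p)p^{k-1}$. To a root $\xi$ of slope $v_p(\xi)<k-1$, Amice--V\'elu and Vishik attached a distribution $\mu_{f,\xi}$ on $\Zp^{\times}$ which interpolates the critical values of the twists of $f$ (\cite{AV75}, \cite{Vi76}, \cite{MTT86}). Put $u:=1+p$ and let $\omega$ be the Teichm\"uller character. For $i\in\mathbb{Z}/(p-1)$, the $i$-th branch of the $p$-adic $L$-function is the function
$$\LL_{f,\xi,i}(w):=\int_{\Zp^{\times}}\omega(x)^i(1+w)^{\log x/\log u}\,d\mu_{f,\xi}(x)$$
on the open unit disc. For a character $\eta$ of $\Zp^\times$ of $p$-power order, one writes
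$$L_p(f,\xi,\omega^i\eta,s):=\LL_{f,\xi,i}(\eta(u)u^{s-1}-1).$$
The Iwasawa main conjecture interprets the zeros of these functions in terms of Selmer groups, but it does not say where they are.

The known results on the location of the zeros concern a single form and the boundary of the disc. The functions have infinitely many zeros in many cases (\cite{Po03}, \cite{LLZ10}, \cite{Bel12}). For critical slope, Pollack--Stevens (\cite{PS11}) found patterns in the valuations of the zeros by computation, and Loeffler--Zerbes (\cite{LZ13}) explained them using Wach modules. For the bounded $p$-adic $L$-functions of Dirichlet characters, there are conjectures based on $p$-adic random matrices (\cite{EJV11}, \cite{KSV26}). We do not know of an earlier result which counts the zeros of $L_p(f,\xi,\omega^i,s)$ asymptotically, or which exhibits an analogue of the critical line for them.

Our starting point is the theorem $\delta(V)$ conjectured by Perrin-Riou (\cite{Per94}), in the form proved by Nakamura (\cite{Na14}) using Berger's differential equation $\mathbf{N}_{\mathrm{rig}}(D)$. The functions $\LL_{f,\alpha,i}$ and $\LL_{f,\beta,i}$ are the two coordinates of the image of Kato's zeta element under Perrin-Riou's big logarithm. By $\delta(V)$, the determinant of this map is a $\Gamma$-factor, up to the contribution of some torsion modules. In the variable $s$, this $\Gamma$-factor has $k-1$ zeros, all of which are integers. The theorem gives no such information on a single coordinate. In this article we show that, for large $k$, the two coordinates share these zeros in an approximate sense. One has about $v_p(\alpha)$ zeros, the other has about $v_p(\beta)$ zeros, and almost all of them stay close to $\Zp$.

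\subsection{Zeros in the central disc}
Fix $N\geqq1$ prime to $p$ and an odd representation $\overline{\rho}:G_{\mathbb{Q}}\to\mathrm{GL}_2(\mathbb{F})$ over a finite field of characteristic $p$, unramified outside $Np$. We assume the following conditions, which are those of Theorem 1.1 of \cite{Na23}. Here $\overline{\chi}$ is the mod $p$ cyclotomic character.
\begin{itemize}
\item[(a)] $p\geqq5$, and $\overline{\rho}|_{G_{\mathbb{Q}(\zeta_p)}}$ is absolutely irreducible.
\item[(b)] $\overline{\rho}|_{G_{\Qp}}$ has only scalar endomorphisms, and is not a twist of $\left(\begin{smallmatrix}1&*\\0&\overline{\chi}^j\end{smallmatrix}\right)$ with $j\in\{0,\pm1\}$.
\end{itemize}
Let $\mathcal{F}$ be the set of normalized newforms of level dividing $N$, of any character and any weight $k\geqq 2$, whose residual representation is $\overline{\rho}$. Zeros are always counted with multiplicity. Our main theorem is the following (Theorem \ref{central} and \S\ref{modular}).

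\begin{thm}\label{A}
There is a constant $C>0$ with the following property. Let $f\in\mathcal{F}$ be a form of weight $k$ such that
\begin{equation}\label{slope}
C\log k\leqq v_p(a_p)\leqq\frac{k-1}{p+1}-C\log k .
\end{equation}
Let $\xi\in\{\alpha,\beta\}$, $h:=v_p(\xi)$ and $i\in\mathbb{Z}/(p-1)$. Then the multiset $Z$ of zeros of $L_p(f,\xi,\omega^i,s)$ in $\mathcal{O}_{\Cp}$ satisfies
\begin{itemize}
\item[(1)] $\#Z=h+O(\log k)$,
\item[(2)] $\displaystyle\sum_{s\in Z}\dist(s,\Zp)=O(\log k)$,
\item[(3)] $\#\{s\in Z\mid |s-a|\leqq p^{-n}\}=\dfrac{h}{p^n}+O(p^n\log k)$ for all $a\in\Zp$ and $n\geqq0$.
\end{itemize}
The constant $C$ and the implied constants depend only on $p$, $N$ and $\overline{\rho}$.
\end{thm}

\begin{rem}
Part (1) corresponds to the Riemann--von Mangoldt formula. Part (2) corresponds to the bounds of Littlewood and Selberg for the sum of the distances of the zeros of $\zeta(s)$ to the critical line (Chapter IX of \cite{Ti86}). It says that the mean distance of a zero to $\Zp$ is $O(h^{-1}\log k)$. In particular, the zeros become equidistributed for the Haar measure of $\Zp$ as soon as $h/\log k\to\infty$, which is automatic for the root of larger slope. We do not prove that any zero lies exactly in $\Zp$.
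\end{rem}

\begin{rem}
Gouv\^ea (\cite{Go01}) observed that the numbers $v_p(a_p)/(k-1)$ appear to be equidistributed in $[0,\frac{1}{p+1}]$. Liu--Truong--Xiao--Zhao (\cite{LTXZ23}) proved this when $p\geqq11$ and $\overline{\rho}|_{G_{\Qp}}$ is reducible and very generic. In that case \eqref{slope} holds for a proportion tending to $1$ of the forms of weight $k$ on $\Gamma_0(N)$ in $\mathcal{F}$. The constant $\frac1{p+1}$ appears in our proof independently of these works (see Remark \ref{sharp}). Ordinary forms and forms with $a_p=0$ are not covered by the theorem.
\end{rem}

\begin{rem}
Conditions (a) and (b) serve only to put Kato's zeta elements in a family. Colmez--Wang (\cite{CW21}) construct such families under weaker conditions. The result which we actually prove is local, and holds for every odd $p$ and every Iwasawa cohomology class of an affinoid family of two dimensional representations of $G_{\Qp}$.
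\end{rem}

\subsection{Zeros on the weight space}
Put $\nu_n:=1/(p^{n-1}(p-1))$ for $n\geqq 0$, so that $\nu_n=v_p(\zeta_{p^n}-1)$ for $n\geqq1$. In the variable $w$, the critical line $\Zp$ becomes $p\Zp$. The second theorem describes the remaining zeros (Theorem \ref{outer} and \S\ref{modular}).

\begin{thm}\label{B}
Let $f,\xi,h,i$ be as in Theorem \ref{A}.
\begin{itemize}
\item[(1)] If $\nu_{n+1}<\nu<\nu_n$ and $\nu\leqq1$, then $\LL_{f,\xi,i}$ has $p^nh+O_\nu(\log k)$ zeros with $v_p(w)\geqq\nu$.
\item[(2)] If $B$ is a closed disc in the open unit disc which does not meet $p\Zp$, then $\LL_{f,\xi,i}$ has $O_B(\log k)$ zeros in $B$.
\end{itemize}
\end{thm}

Thus about $(p^n-p^{n-1})h$ zeros lie near the circle $v_p(w)=\nu_n$, but they do not cluster at any point. In particular they avoid the points $\zeta_{p^n}u^j-1$ at which the $\Gamma$-factor vanishes.

\begin{corollary}\label{C}
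Let $f,\xi,i$ be as in Theorem \ref{A}.
\begin{itemize}
\item[(1)] Every zero of $L_p(f,\xi,\omega^i,s)$ in $\mathcal{O}_{\Cp}$ has multiplicity $O(\sqrt{k\log k})$.
\item[(2)] If $\eta\neq1$ has $p$-power order, then $L_p(f,\xi,\omega^i\eta,s)$ has $O_\eta(\log k)$ zeros in $\mathcal{O}_{\Cp}$.
\end{itemize}
\end{corollary}

There is also a consequence for the complex $L$-function. For $0\leqq j\leqq k-2$, let $r_j(f):=j!\,L(f,j+1)/((-2\pi\sqrt{-1})^j\Omega_f^{\pm})\in\overline{\mathbb{Q}}$ be the normalized critical values, where the period $\Omega_f^{\pm}$ depends only on the parity of $j$.

\begin{corollary}\label{D}
Let $f,i$ be as in Theorem \ref{A} and put $h:=v_p(a_p)$. Let $\mathcal{J}$ be the set of $j\equiv i \bmod (p-1)$ with $0\leqq j\leqq k-2$ and $j\neq h,k-2-h$. There is a real number $c=c(f,i)$ such that
$$v_p(r_j(f))\geqq c+\max\{0,\ h-j,\ h-(k-2-j)\}-O(\log k)$$
for all $j\in\mathcal{J}$, and the two sides differ by $O(\log k)$ for at least $k/p^2$ elements of $\mathcal{J}$.
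\end{corollary}

We now describe the method. The forms in $\mathcal{F}$ lie in a single affinoid of the deformation space. On a fixed annulus, the matrices of $\varphi$ and of the connection on their $(\varphi,\Gamma)$-modules are therefore bounded independently of $k$, although the Hodge--Tate weights and the slopes are not. This gives upper bounds for the two crystalline coordinates of the zeta element. To get lower bounds, we show that their Wronskian is large on one circle $v_p(T)=\nu_n$. Both inequalities of \eqref{slope} are used here, through a count of the zeros which the Hodge filtration forces on that circle. Away from the origin the Wronskian is divisible by $t^{k-2}$, and convexity then carries the lower bound to the other radii. Jensen's formula, averaged over $\Zp$, converts these estimates into Theorem \ref{A}.

Three of the tools have been used before. The divisibility of a Wronskian by powers of $t$ is the key to Berger's work on universal norms (\cite{Ber05}). The ideal of coefficients in Lemma \ref{normalize} is the classical device of Bautin (\cite{Bau52}) for bounding zeros in analytic families. A comparison of norms under the Mellin transform, as in Lemma \ref{mellin}, appears in \cite{LZ13}.

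\subsection*{Notation.}
We fix embeddings of $\overline{\mathbb{Q}}$ into $\mathbb{C}$ and $\Cp$, and normalize $v_p(p)=1$ and $|p|=1/p$. The symbol $\log_p$ is the real logarithm to base $p$. We identify $\Gamma:=\mathrm{Gal}(\Qp(\mu_{p^\infty})/\Qp)$ with $\Zp^\times$, write $\sigma_a$ for the element corresponding to $a$, and put $\gamma:=\sigma_u$. We put
$$t:=\log(1+T),\qquad \nabla:=t(1+T)\frac{d}{dT},\qquad q_n:=\frac{\varphi^n(T)}{\varphi^{n-1}(T)}\quad(n\geqq1).$$
For an affinoid algebra $A$, let $\R_A^+$ (resp.\ $\R_A^{(n)}$) be the ring of power series (resp.\ Laurent series) over $A$ which converge for $v_p(T)>0$ (resp.\ for $0<v_p(T)\leqq\nu_n$). The Robba ring is $\R_A:=\bigcup_n\R_A^{(n)}$. The Hodge--Tate weight of $\Qp(1)$ is $1$.

\section{Uniform estimates for crystalline $(\varphi,\Gamma)$-modules}
This section is local, and $p$ is any odd prime. We collect facts on Gauss norms in \S\ref{gauss} and on the Mellin transform in \S\ref{mel}. In \S\ref{fam} we fix a family and describe its crystalline points, and in \S\ref{upper} we prove upper bounds at these points. The matching lower bounds are proved in \S\ref{lower}.

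\subsection{Gauss norms and Wronskians}\label{gauss}
For a Laurent series $F=\sum c_jT^j$ over $\Cp$ which converges on the circle $v_p(T)=\nu$, put
$$|F|_\nu:=\max_j|c_j|p^{-j\nu},\qquad \ell(F,\nu):=\log_p|F|_\nu .$$
If $F\neq0$ is analytic on an annulus, then $\ell(F,\nu)$ is convex and piecewise affine in $\nu$. Let $d^+(F,\nu)$ and $d^-(F,\nu)$ be the largest and the smallest index at which the maximum is attained. They are the negatives of the left and the right derivative of $\ell(F,\nu)$, and $d^+-d^-$ is the number of zeros of $F$ on the circle. If $F$ is a power series, $d^+(F,\nu)$ is the number of its zeros with $v_p(T)\geqq\nu$.

Put $\tau(\nu):=\ell(t,\nu)$. For $n\geqq0$, the interval $[\nu_{n+1},\nu_n]$ has length $p^{-n}$, and $\tau(\nu)=n-p^n\nu$ on it. Hence $\tau(\nu/p)=\tau(\nu)+1$ for $\nu\leqq\nu_0$. For $\nu<\nu_0$ we have
\begin{equation}\label{phipsi}
|\varphi(F)|_{\nu/p}=|F|_\nu,\qquad|\psi(G)|_\nu\leqq p\,|G|_{\nu/p},
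\end{equation}
where the second formula comes from $\varphi\psi(G)=\frac1p\sum_{\zeta^p=1}G(\zeta(1+T)-1)$. For power series, \eqref{phipsi} extends to $\nu=\nu_0$ by continuity.

\begin{lemma}\label{convex}
Let $M\geqq0$.
\begin{itemize}
\item[(1)] Let $n\geqq1$ and $h\in\mathbb{R}$, and let $F$ be analytic for $\nu_{n+1}\leqq v_p(T)\leqq\nu_{n-1}$. Assume that $\ell(F,\nu)\leqq h\tau(\nu)+M$ on this interval and that $\ell(F,\nu_n)\geqq h\tau(\nu_n)-M$. Then
$$p^{n-1}(h-2M)\leqq d^-(F,\nu_n)\leqq d^+(F,\nu_n)\leqq p^n(h+2M).$$
\item[(2)] Let $g$ be a convex function on a compact interval $I$. Assume that $g\leqq M$ on $I$ and that $g(\nu')\geqq-M$ at an interior point $\nu'$. Then $g=O(M)$ on $I$, and the one-sided derivatives of $g$ at an interior point $\nu''$ are $O(M)$. The constants depend only on $I$, $\nu'$ and $\nu''$.
\end{itemize}
\end{lemma}
\begin{proof}
For (1), compare the derivatives at $\nu_n$ with the slopes of the chords over $[\nu_{n+1},\nu_n]$ and $[\nu_n,\nu_{n-1}]$. For (2), given $\nu\in I$, write $\nu'$ as a convex combination of $\nu$ and the endpoint of $I$ on the other side of $\nu'$. The coefficient of $\nu$ is bounded away from zero, so $g(\nu)\geqq-O(M)$. The derivatives are then bounded by slopes of chords.
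\end{proof}

We write $W(F,G):=F\frac{dG}{dT}-G\frac{dF}{dT}$.

\begin{lemma}\label{wronski}
Let $F,G$ be non-zero and analytic on an open annulus containing the circle $v_p(T)=\nu$, and put $d:=d^+(G,\nu)-d^+(F,\nu)\in\mathbb{Z}$. Then
$$p^{-v_p(d)}p^{\nu}|F|_\nu|G|_\nu\leqq|W(F,G)|_\nu\leqq p^\nu|F|_\nu|G|_\nu .$$
\end{lemma}
\begin{proof}
The upper bound is clear. For small $\varepsilon>0$, neither $F$ nor $G$ has a zero with $\nu-\varepsilon<v_p(T)<\nu$. On this annulus, the Laurent series $TW(F,G)/FG$ has constant term $d$, the residue of $d\log(G/F)$. Its Gauss norms are therefore at least $p^{-v_p(d)}$, and we pass to the limit at $\nu$.
\end{proof}

\subsection{the Mellin transform}\label{mel}
Let $E$ be a finite extension of $\Qp$. Every $F\in\R_E^+$ is the Amice transform $\int_{\Zp}(1+T)^xd\mu(x)$ of a unique distribution $\mu$. We define
$$\Mel(F)(w):=\int_{\Zp}(1+w)^{\log(1+px)/\log u}\,d\mu(x).$$
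Since $x\mapsto\log(1+px)/\log u$ is an analytic automorphism of $\Zp$, the map $\Mel$ is a topological isomorphism from $\R_E^+$ onto the same ring in the variable $w$. Put $S(F):=(1+T)\gamma(F)-F$. The identity $1+p(1+ux)=u(1+px)$ gives
\begin{equation}\label{S}
(\gamma-1)\bigl((1+T)\varphi(F)\bigr)=(1+T)\varphi(S(F)),\qquad \Mel(S(F))=w\,\Mel(F).
\end{equation}

\begin{lemma}\label{mellin}
Let $F\in\R_E^+$.
\begin{itemize}
\item[(1)] $|\Mel(F)|_\nu=|F|_\nu$ for $0<\nu\leqq1$.
\item[(2)] If $q_n^r$ divides $F$, then $\Mel(F)$ vanishes at $\zeta u^j-1$ for every primitive $p^n$-th root of unity $\zeta$ and every $0\leqq j\leqq r-1$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) By continuity we may assume that $\nu<1$. We have $S(F)=TF+(1+T)(\gamma-1)F$. The operator norm of $\gamma-1$ for $|\cdot|_\nu$ is at most
$$|\gamma(T)/T-1|_\nu=\max\{p^{-1},p^{-(p-1)\nu}\}<p^{-\nu}.$$
Hence there is $\theta<1$ such that $|S^j(1)-T^j|_\nu\leqq\theta p^{-j\nu}$ for all $j$. So the map $\Mel^{-1}:\sum c_jw^j\mapsto\sum c_jS^j(1)$ is an isometry.

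(2) By assumption, $\mu$ kills the functions $\zeta'^{\,x}x^j$ with $j\leqq r-1$ and $\zeta'$ a primitive $p^n$-th root of unity. Let $\eta$ be the character of $1+p\Zp$ with $\eta(u)=\zeta$. The function $\eta(1+px)$ has period $p^n$, and the substitution $x\mapsto x+p^{n-1}$ multiplies it by $\eta(1+p^n)\neq1$. It is therefore a linear combination of the functions $\zeta'^{\,x}$, and $\int\eta(1+px)(1+px)^jd\mu=0$.
\end{proof}

\subsection{crystalline points of a family}\label{fam}
Until the end of \S\ref{out}, we fix a $\Qp$-affinoid algebra $A$ and a continuous representation $V$ of $G_{\Qp}$ on a free $A$-module of rank two. Let $D$ be the associated $(\varphi,\Gamma)$-module over $\R_A$. Its formation commutes with base change (\cite{BC08}, \cite{KL10}, \S2.2 of \cite{KPX14}). We also fix an element $y\in D^{\psi=1}$ on which $\mu_{p-1}\subseteq\Gamma$ acts by a character, and put
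$$m:=\psi((1+T)^{-1}y).$$

Choose $n_0\geqq1$ such that $D$ comes from a finite projective $\R_A^{(n_0)}$-module $D^{(n_0)}$ with the following properties: it is stable under $\Gamma$, it contains $y$ and $m$, and $\varphi(D^{(n_0)})$ generates $\R_A^{(n_0+1)}D^{(n_0)}$. The derivative $\nabla$ of the $\Gamma$-action preserves $D^{(n_0)}$. Choose $e_1,\dots,e_g\in D^{(n_0)}$ and linear forms $\pi_1,\dots,\pi_g$ on $D^{(n_0)}$ such that $e=\sum_j\pi_j(e)e_j$ for all $e$.

A point is a continuous homomorphism $x:A\to E$ to a finite extension of $\Qp$, which we enlarge when necessary. Specialization is indicated by a subscript $x$, which we omit on $e_j$ and $\pi_j$. For $e\in D_x^{(n_0)}$, put $\ell(e,\nu):=\max_j\ell(\pi_j(e),\nu)$.

\begin{defn}
Let $C>0$. A point $x$ is \emph{$C$-admissible of weight $k\geqq2$} if
\begin{itemize}
\item[(1)] $V_x$ is crystalline with Hodge--Tate weights $\{0,k-1\}$,
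\item[(2)] $m_x\neq0$,
\item[(3)] the eigenvalues of $\varphi$ on $\Dcr(V_x)$ can be written $\alpha^{-1},\beta^{-1}$ with
$$C\log k\leqq v_p(\alpha)\leqq\frac{k-1}{p+1}-C\log k .$$
\end{itemize}
\end{defn}

For such a point we put $r:=k-1$, and $h_\xi:=v_p(\xi)$ for $\xi\in\{\alpha,\beta\}$. Since $h_\alpha+h_\beta=r$, condition (3) implies
\begin{equation}\label{gaps}
r-h_\xi\geqq C\log k\quad(\xi=\alpha,\beta),\qquad h_\beta-ph_\alpha\geqq C\log k .
\end{equation}

\emph{Implied constants may depend on $A$, $V$, $y$ and the choices made above, but not on $x$, $k$ or $C$. An estimate involving $\nu$ is uniform on each compact subset of the stated range, with a constant depending on that subset.} For example, a fixed $F\in\R_A^{(n)}$ satisfies $\ell(F_x,\nu)\leqq O(1)$ for $\nu\in(0,\nu_n]$.

Let $x$ be $C$-admissible. As the Hodge--Tate weights are non-negative, we have
$$D_x\subseteq\mathbf{N}_{\mathrm{rig}}(D_x)=\R_E\otimes_E\Dcr(V_x)\subseteq D_x[1/t]$$
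(\cite{Ber02}, \cite{Ber08}; see Theorem 3.5 and Lemma 3.16 of \cite{Na14}). Let $\lambda_\alpha,\lambda_\beta:\mathbf{N}_{\mathrm{rig}}(D_x)\to\R_E$ be the coordinates for a basis of eigenvectors of $\varphi$ with eigenvalues $\alpha^{-1},\beta^{-1}$. They commute with $\Gamma$ and $\nabla$. Choose $(a,b)\neq(0,0)$ in $E^2$ such that $a\lambda_\alpha+b\lambda_\beta$ kills the line $\mathrm{Fil}^0\Dcr(V_x)$, and put
$$\kappa_n:=a\alpha^n\lambda_\alpha+b\beta^n\lambda_\beta .$$
Then we have
\begin{equation}\label{comm}
\lambda_\xi\varphi=\xi^{-1}\varphi\lambda_\xi,\quad\lambda_\xi\psi=\xi\psi\lambda_\xi,\quad\kappa_{n+1}\varphi=\varphi\kappa_n,\quad\kappa_n\psi=\psi\kappa_{n+1}.
\end{equation}

\begin{lemma}\label{hodge}
\begin{itemize}
\item[(1)] If $e\in D_x^{(n_0)}$, then $\lambda_\xi(e)\in\R_E^{(n_0)}$, and $q_n^r$ divides $\kappa_n(e)$ for all $n\geqq n_0$.
\item[(2)] If $z\in D_x^{\psi=1}$ and $e=\psi((1+T)^{-1}z)$, then $\lambda_\xi(z),\lambda_\xi(e)\in\R_E^+$, and $q_n^r$ divides $\kappa_n(e)$ for all $n\geqq1$.
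\end{itemize}
\end{lemma}
\begin{proof}
(1) We have $\lambda_\xi(D_x^{(n_0)})\subseteq\R_E^{(n)}$ for large $n$. If this holds for some $n>n_0$, then $\lambda_\xi(\varphi e)\in\R_E^{(n)}$, and hence $\lambda_\xi(e)=\xi\psi(\lambda_\xi(\varphi e))\in\R_E^{(n-1)}$. This proves the first assertion. Put $E_n:=E\otimes_{\Qp}\Qp(\zeta_{p^n})$. For large $n$, the map
$$\iota_n:F\otimes d\mapsto F(\zeta_{p^n}\exp(t/p^n)-1)\otimes\varphi^{-n}(d)$$
sends $D_x^{(n_0)}$ into $\mathbf{D}^+_{\mathrm{dif},n}(D_x)=E_n[[t]]\otimes\mathrm{Fil}^0\Dcr(V_x)+t^rE_n[[t]]\otimes\Dcr(V_x)$. So the divisibility holds for large $n$. If it holds at level $n+1>n_0$ for all $e$, then $q_{n+1}^r=\varphi(q_n)^r$ divides $\kappa_{n+1}(\varphi e)=\varphi(\kappa_n(e))$. Thus it holds at level $n$.

(2) By Lemma 3.17 (4) of \cite{Na14}, $((\R_E/\R_E^+)\otimes\Dcr(V_x))^{\psi=1}$ vanishes unless $p^j\xi=1$ for some $j\geqq0$ and some $\xi$. This is impossible because $h_\xi>0$. Hence $\lambda_\xi(z)\in\R_E^+$, and then $\lambda_\xi(e)\in\R_E^+$ by \eqref{comm}. The formula for $\varphi\psi$ shows that, for $G\in\R_E^+$ and $n\geqq1$, $q_{n+1}^r\mid G$ implies $q_n^r\mid\psi(G)$. By (1), \eqref{comm} and descending induction, $q_n^r$ divides $\kappa_n(z)$ for all $n\geqq1$. It therefore divides $\kappa_n(e)=\psi((1+T)^{-1}\kappa_{n+1}(z))$.
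\end{proof}

\subsection{upper bounds}\label{upper}
The element $m_x$ can be arbitrarily small as $x$ varies. The next lemma allows us to rescale it without losing uniformity.

\begin{lemma}\label{normalize}
There is a monic polynomial $P\in A[X]$ such that $\widetilde{y}:=P(\gamma)y$ has the following property. For every point $x$ with $m_x\neq0$ there is $c_x\in E^\times$ such that
$$\ell(c_x^{-1}m_x,\nu)=O(1),\qquad\ell(c_x^{-1}\widetilde{y}_x,\nu)\leqq O(1)\qquad(0<\nu\leqq\nu_{n_0}).$$
\end{lemma}
\begin{proof}
Let $J\subseteq A$ be the ideal generated by the Laurent coefficients of the $\pi_j(m)$, and put $A':=A/J$. Then $m$ vanishes in $D_{A'}$. Since $\psi(y)=y$ and $\mu_{p-1}$ acts on $y$ by a character, $(1-\varphi)y$ is a linear combination of the elements $\sigma_\zeta((1+T)\varphi(m))$ with $\zeta\in\mu_{p-1}$. Thus the image of $y$ lies in $D_{A'}^{\varphi=1}$. The residue pairing, for which $\varphi$ and $\psi$ are adjoint, embeds $D_{A'}^{\varphi=1}$ into $\mathrm{Hom}_{A'}(D_{A'}^\vee(1)/(\psi-1),A')$. This is a finite $A'$-module by Proposition 3.3.2 of \cite{KPX14}. Hence there is a monic $P\in A[X]$ such that $P(\gamma)$ kills $D_{A'}^{\varphi=1}$. All the Laurent coefficients of the $\pi_j(\widetilde{y})$ then lie in $J$.

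Choose generators $c_1,\dots,c_q$ of $J$ among the Laurent coefficients of the $\pi_j(m)$, and let $c_x$ be one of the $c_l(x)$ of largest absolute value. The lower bound for $\ell(c_x^{-1}m_x,\nu)$ is clear. As $J$ is closed, the open mapping theorem for $A^q\to J$ gives a constant $K$ such that $|c(x)|\leqq K\|c\|\,|c_x|$ for all $c\in J$ and all $x$, where $\|\cdot\|$ is a Banach norm on $A$. Applying this to each Laurent coefficient gives the upper bounds.
\end{proof}

From now on we divide $y_x$, $m_x$ and $\widetilde{y}_x$ by $c_x$ and keep the same names. For a $C$-admissible point $x$ and $\xi\in\{\alpha,\beta\}$, we define
$$F_\xi:=\lambda_\xi(m_x),\qquad\widetilde{F}_\xi:=\lambda_\xi\bigl(\psi((1+T)^{-1}\widetilde{y}_x)\bigr),\qquad\LL_\xi:=\Mel(F_\xi).$$
These are power series by Lemma \ref{hodge} (2). The operator $z\mapsto(1+T)\varphi\psi((1+T)^{-1}z)$ commutes with $\gamma$, so \eqref{S} gives
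\begin{equation}\label{PL}
\Mel(\widetilde{F}_\xi)=P_x(1+w)\,\LL_\xi .
\end{equation}
We also put $\ell(\lambda_\xi,\nu):=\max_j\ell(\lambda_\xi(e_j),\nu)$. This is a convex function on $(0,\nu_{n_0}]$, and $\ell(\lambda_\xi(e),\nu)\leqq\ell(\lambda_\xi,\nu)+\ell(e,\nu)$. Multiplying the eigenvectors by powers of $p$, we arrange that $\ell(\lambda_\xi,\nu_{n_0})=h_\xi\tau(\nu_{n_0})+O(1)$.

\begin{lemma}\label{up}
Let $x$ be $C$-admissible and $\xi\in\{\alpha,\beta\}$.
\begin{itemize}
\item[(1)] $\ell(\lambda_\xi,\nu)\leqq h_\xi\tau(\nu)+O(1)$ for $0<\nu\leqq\nu_{n_0}$, with equality up to $O(1)$ at each $\nu_n$ with $n\geqq n_0$.
\item[(2)] $\ell(\widetilde{F}_\xi,\nu)\leqq h_\xi\tau(\nu)+O(1)$ for $0<\nu\leqq\nu_0$.
\item[(3)] $\ell(F_\xi,\nu)\leqq h_\xi\tau(\nu)+O(1)$ for $0<\nu\leqq1$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The families $(e_j)$ and $(\varphi(e_j))$ are expressed in terms of each other by fixed matrices over $\R_A^{(n_0+1)}$. By \eqref{phipsi} and \eqref{comm}, it follows that
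$$\ell(\lambda_\xi,\nu/p)=\ell(\lambda_\xi,\nu)+h_\xi+O(1).$$
This gives the equality at the points $\nu_n$. The inequality follows by convexity, since $\tau$ is affine between two consecutive such points.

(2) Put $G:=\lambda_\xi(\widetilde{y}_x)\in\R_E^+$. By (1) and Lemma \ref{normalize}, $\ell(G,\nu)\leqq h_\xi\tau(\nu)+O(1)$ for $\nu\leqq\nu_{n_0}$. We have $G=\xi\psi(G)$ and $\widetilde{F}_\xi=\xi\psi((1+T)^{-1}G)$. By \eqref{phipsi}, both $\ell(G,\nu)$ and $\ell(\widetilde{F}_\xi,\nu)$ are at most $\ell(G,\nu/p)-h_\xi+1$ for $\nu\leqq\nu_0$. Applying this $n_0$ times proves (2).

(3) Since $P$ is fixed and monic, $\ell(P_x(1+w),\nu)=O(1)$. So (3) follows from (2), \eqref{PL} and Lemma \ref{mellin} (1).
\end{proof}

\subsection{lower bounds}\label{lower}
All the results on zeros will be deduced from Lemma \ref{up} (2) and the following theorem.

\begin{thm}\label{main}
There is $C>0$ such that every $C$-admissible point of weight $k$ satisfies the following.
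\begin{itemize}
\item[(1)] $\ell(\LL_\xi,\nu)=\ell(F_\xi,\nu)=h_\xi\tau(\nu)+O(\log k)$ for $\xi\in\{\alpha,\beta\}$ and $0<\nu\leqq1$.
\item[(2)] $ab\neq0$, and $\ell(a\alpha^n\LL_\alpha,\nu_n)=\ell(b\beta^n\LL_\beta,\nu_n)+O(\log k)$ for each $n\geqq1$.
\end{itemize}
\end{thm}

\begin{proof}
We first work on a single circle. Put $n:=n_0+1$. Let $e$ be $m_x$, or one of the elements $e_j$ or $e_j+e_l$. By Lemma \ref{up} (1), $\ell(\lambda_\xi(e),\nu)\leqq h_\xi\tau(\nu)+O(1)$ on $[\nu_{n+1},\nu_{n-1}]$. We call $\lambda_\xi(e)$ \emph{large} if
$$\ell(\lambda_\xi(e),\nu_n)\geqq h_\xi\tau(\nu_n)-O(\log k).$$
We will use this notion finitely many times, with constants independent of $C$, and we take $C$ large in terms of these constants. If $\lambda_\xi(e)$ is large, Lemma \ref{convex} (1) gives
\begin{equation}\label{deg}
p^{n-1}h_\xi-O(\log k)\leqq d^-(\lambda_\xi(e),\nu_n)\leqq d^+(\lambda_\xi(e),\nu_n)\leqq p^nh_\xi+O(\log k).
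\end{equation}
We claim the following.
\begin{itemize}
\item[(i)] If $\lambda_\alpha(e)$ is large, then $|a\alpha^n\lambda_\alpha(e)|_{\nu_n}\leqq|b\beta^n\lambda_\beta(e)|_{\nu_n}$. If $\lambda_\beta(e)$ is large, the opposite inequality holds.
\item[(ii)] If both are large, then $\ell(W(\lambda_\alpha(e),\lambda_\beta(e)),\nu_n)\geqq r\tau(\nu_n)-O(\log k)$.
\end{itemize}

Suppose that (i) fails for $\xi$. Then the term of $\kappa_n(e)$ containing $\lambda_\xi(e)$ strictly dominates the other term near $\nu_n$. So $\lambda_\xi(e)$ has as many zeros on the circle $v_p(T)=\nu_n$ as $\kappa_n(e)$, namely at least $(p^n-p^{n-1})r$ by Lemma \ref{hodge} (1). By \eqref{deg}, it has at most $(p^n-p^{n-1})h_\xi+O(\log k)$. This contradicts the first inequality of \eqref{gaps}.

For (ii), put $d:=d^+(\lambda_\beta(e),\nu_n)-d^+(\lambda_\alpha(e),\nu_n)$. By \eqref{deg} and the second inequality of \eqref{gaps},
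$$0<p^{n-1}(h_\beta-ph_\alpha)-O(\log k)\leqq d\leqq O(k).$$
Hence $v_p(d)=O(\log k)$, and (ii) follows from Lemma \ref{wronski}.

Next, choose $j$ and $l$ such that $\ell(\lambda_\alpha(e_j),\nu_n)=\ell(\lambda_\alpha,\nu_n)$ and $\ell(\lambda_\beta(e_l),\nu_n)=\ell(\lambda_\beta,\nu_n)$. One of $e_j$, $e_l$, $e_j+e_l$ attains both maxima, and we now let $e$ denote this element. Both of its coordinates are large by Lemma \ref{up} (1). By (i), $|a\alpha^n\lambda_\alpha(e)|_{\nu_n}=|b\beta^n\lambda_\beta(e)|_{\nu_n}$. Thus $ab\neq0$ and
\begin{equation}\label{balance}
\log_p|a\alpha^n|+h_\alpha\tau(\nu_n)=\log_p|b\beta^n|+h_\beta\tau(\nu_n)+O(1).
\end{equation}
Put $\delta:=\lambda_\alpha\wedge\lambda_\beta$. Since $\delta(e\wedge\nabla e)=t(1+T)W(\lambda_\alpha(e),\lambda_\beta(e))$, (ii) gives
$$\ell(\delta(e\wedge\nabla e),\nu_n)\geqq r\tau(\nu_n)-O(\log k).$$

We now pass from $e$ to $m_x$. By Lemma \ref{normalize}, there is $\pi\in\{\pi_1,\dots,\pi_g\}$ with $\ell(\pi(m_x),\nu_n)=O(1)$. Since $D_x$ has rank two, $m_x\wedge e\wedge\nabla e=0$. Contracting with $\pi$ and applying $\delta$, we obtain
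$$\pi(m_x)\,\delta(e\wedge\nabla e)=\pi(e)\,\delta(m_x\wedge\nabla e)-\pi(\nabla e)\,\delta(m_x\wedge e).$$
The elements $e$ and $\nabla e$ are specializations of members of a fixed finite subset of $D^{(n_0)}$. Taking norms at $\nu_n$ and using Lemma \ref{up} (1), we find
$$r\tau(\nu_n)-O(\log k)\leqq\max\{\ell(F_\alpha,\nu_n)+h_\beta\tau(\nu_n),\ \ell(F_\beta,\nu_n)+h_\alpha\tau(\nu_n)\}.$$
So one of $F_\alpha$, $F_\beta$ is large. By (i) for $m_x$ and \eqref{balance}, the other is large too. By (ii), the Wronskian $W:=W(F_\alpha,F_\beta)$ satisfies
\begin{equation}\label{Wlarge}
\ell(W,\nu_n)\geqq r\tau(\nu_n)-O(\log k).
\end{equation}

Finally, we pass to the other radii. For every $n'\geqq1$ we have $b\beta^{n'}W=W(F_\alpha,\kappa_{n'}(m_x))$, which is divisible by $q_{n'}^{r-1}$ by Lemma \ref{hodge} (2). Hence $Q:=W/t^{r-1}$ is analytic on the punctured open unit disc, and $\ell(Q,\nu)$ is convex. By Lemmas \ref{wronski} and \ref{up} (3), $\ell(Q,\nu)\leqq O(1)$ for $0<\nu\leqq1$. By \eqref{Wlarge} and Lemma \ref{convex} (2), $\ell(Q,\nu)=O(\log k)$ in the same range. Therefore
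$$\ell(F_\alpha,\nu)+\ell(F_\beta,\nu)\geqq\ell(W,\nu)-\nu\geqq(h_\alpha+h_\beta)\tau(\nu)-O(\log k).$$
Together with Lemma \ref{up} (3) and Lemma \ref{mellin} (1), this proves (1). The quantity $\log_p|\xi^{n'}|+h_\xi\tau(\nu_{n'})$ does not depend on $n'$, so \eqref{balance} holds with any $n'\geqq1$ in place of $n$. With (1), this proves (2).
\end{proof}

\begin{rem}\label{sharp}
The constant $\frac1{p+1}$ is forced by the Hodge filtration. Fix $\varepsilon>0$, and consider a crystalline point of large weight with $0<h_\alpha\leqq(\frac12-\varepsilon)k$. Suppose that $\ell(F_\xi,\nu)-h_\xi\tau(\nu)$ is constant up to $O(\log k)$ on $[\nu_3,\nu_1]$ for both $\xi$. Then one of the two terms of $\kappa_2(m_x)$ dominates the other outside an interval of length $O(k^{-1}\log k)$. So $\kappa_2(m_x)$ has at most $p^2h_\beta-ph_\alpha+O(\log k)$ zeros on the circle $v_p(T)=\nu_2$. It has at least $(p^2-p)r$, and hence $h_\alpha\leqq\frac{r}{p+1}+O(\log k)$.
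\end{rem}

\section{Zeros of $p$-adic $L$-functions}
We now turn the estimates of \S2 into statements on zeros. The disc $v_p(w)\geqq1$ is treated in \S\ref{cent}, and the rest of the open unit disc in \S\ref{out}. In these two subsections, $C$ is as in Theorem \ref{main} and $x$ is a $C$-admissible point of weight $k$. In \S\ref{modular} we apply the results to Kato's zeta elements.

\subsection{the central disc}\label{cent}
Fix $\xi\in\{\alpha,\beta\}$ and put $h:=h_\xi$. The map $s\mapsto u^s-1$ identifies the closed unit disc with the disc $v_p(w)\geqq1$, and $\Zp$ with $p\Zp$. Let $Z$ be the multiset of zeros of $\LL_\xi(u^s-1)$ in $\mathcal{O}_{\Cp}$. In this subsection, $a$ denotes an element of $\Zp$. We put
$$S_n(a):=\sum_{s\in Z}\min\{n,v_p(s-a)\},\qquad\theta_n:=\sum_{l=1}^np^{-l},\qquad n_k:=\lceil\log_pk\rceil .$$

\begin{lemma}\label{jensen}
We have $S_n(a)\geqq h\theta_n-O(\log k)$, uniformly for $a\in\Zp$ and $0\leqq n\leqq n_k$.
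\end{lemma}
\begin{proof}
Let $\mu$ be the distribution with Amice transform $\widetilde{F}_\xi$, and put $b_j:=\frac{p^j}{j!}\int_{\Zp}z^jd\mu(z)$. Then
$$G(s):=\Mel(\widetilde{F}_\xi)(u^s-1)=\int_{\Zp}(1+pz)^sd\mu(z)=\sum_{j\geqq0}b_j\,s(s-1)\cdots(s-j+1),$$
while $\widetilde{F}_\xi(\exp(t)-1)=\sum_jb_j(t/p)^j$. For $\nu\geqq1$, the map $t\mapsto\exp(t)-1$ is an automorphism of the disc $v_p(t)\geqq\nu$. We have $1\leqq1+\theta_n\leqq\nu_0$, and $\tau(\nu)=-\nu$ on $[1,\nu_0]$. So Lemma \ref{up} (2) at $\nu=1+\theta_n$ gives
$$\log_p|b_j|\leqq-h+(j-h)\theta_n+O(1)$$
uniformly in $j$ and $n$.

Let $B$ be the disc $v_p(s-a)\geqq n$, and let $|\cdot|_B$ be the supremum norm on it. For each $l\leqq n$, at least $jp^{-l}-1$ of the integers $0,\dots,j-1$ are congruent to $a$ modulo $p^l$. Hence $\log_p|s(s-1)\cdots(s-j+1)|_B\leqq n-j\theta_n$, and
$$\log_p|G|_B\leqq-h-h\theta_n+n+O(1).$$
By \eqref{PL}, $G(s)=P_x(u^s)\LL_\xi(u^s-1)$. Since $P$ is monic, $\log_p|P_x(u^s)|_B\geqq-(n+1)\deg P$. Therefore
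$$\log_p|\LL_\xi(u^s-1)|_B\leqq-h-h\theta_n+O(\log k).$$
By the Weierstrass preparation theorem, the left side is $\ell(\LL_\xi,1)-S_n(a)$. By Theorem \ref{main}, $\ell(\LL_\xi,1)=-h+O(\log k)$.
\end{proof}

\begin{thm}\label{central}
The multiset $Z$ satisfies $(1)$, $(2)$ and $(3)$ of Theorem \ref{A}.
\end{thm}
\begin{proof}
By convexity and Theorem \ref{main},
\begin{equation}\label{count}
\#Z=d^+(\LL_\xi,1)\leqq\frac{\ell(\LL_\xi,\nu_1)-\ell(\LL_\xi,1)}{1-\nu_1}=h+O(\log k).
\end{equation}
Let $s\in\mathcal{O}_{\Cp}$, and write $\dist(s,\Zp)=p^{-\varrho}$ with $0\leqq\varrho\leqq\infty$. The set of $a\in\Zp$ with $v_p(s-a)\geqq z$ has Haar measure $p^{-\lceil z\rceil}$ if $0<z\leqq\varrho$, and is empty if $z>\varrho$. Hence
$$\int_{\Zp}v_p(s-a)\,da=\frac1{p-1}-\int_\varrho^\infty p^{-\lceil z\rceil}dz\leqq\frac1{p-1}-\frac{\dist(s,\Zp)}{p\log p}.$$
We integrate the inequality of Lemma \ref{jensen} for $n=n_k$ over $a\in\Zp$. As $h\theta_{n_k}=\frac h{p-1}+O(1)$, we get
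$$0\leqq\frac1{p\log p}\sum_{s\in Z}\dist(s,\Zp)\leqq\frac{\#Z-h}{p-1}+O(\log k).$$
With \eqref{count}, this proves both (1) and (2).

Assertion (3) is (1) for $n=0$, and is trivial for $n>n_k$. Let $1\leqq n\leqq n_k$. The function $S_n$ is constant on the residue classes modulo $p^n$, and its mean is at most $\theta_n\#Z=h\theta_n+O(\log k)$. By Lemma \ref{jensen}, it follows that $S_n(a)=h\theta_n+O(p^n\log k)$ for every $a$. The same holds for $n-1$, so
$$S_n(a)-S_{n-1}(a)=hp^{-n}+O(p^n\log k).$$
A zero $s$ contributes $1$ to the left side if $v_p(s-a)\geqq n$, and $0$ if $v_p(s-a)\leqq n-1$. Each remaining zero contributes at most $1$ and satisfies $\dist(s,\Zp)>p^{-n}$. By (2), there are $O(p^n\log k)$ of these.
\end{proof}

\subsection{the other discs}\label{out}
On the weight space, the role of the derivative is played by the shift $(\sigma G)(w):=G(u(1+w)-1)$. It is an isometry for $|\cdot|_\nu$ when $\nu\leqq1$, and for the supremum norm on any closed disc of radius at least $1/p$. Put
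$$\Delta(F,G):=F\,\sigma G-G\,\sigma F .$$

\begin{lemma}\label{shift}
Let $F,G$ be non-zero and analytic on the open unit disc, and let $0<\nu<1$. If $d:=d^+(G,\nu)-d^+(F,\nu)>0$, then $|\Delta(F,G)|_\nu\geqq p^{-2v_p(d)-1}|F|_\nu|G|_\nu$.
\end{lemma}
\begin{proof}
Put $\varepsilon:=\sigma^dw-w=(u^d-1)(1+w)$, so that $|\varepsilon|_\nu=p^{-v_p(d)-1}$. By Taylor's formula,
$$|F\sigma^dG-G\sigma^dF-\varepsilon W(F,G)|_\nu\leqq(p^\nu|\varepsilon|_\nu)^2|F|_\nu|G|_\nu .$$
By Lemma \ref{wronski} and since $\nu<1$, the right side is smaller than $|\varepsilon W(F,G)|_\nu$. Hence
$$|F\sigma^dG-G\sigma^dF|_\nu=|\varepsilon W(F,G)|_\nu\geqq p^{-2v_p(d)-1}|F|_\nu|G|_\nu .$$
The left side equals $|F|_\nu^2\,|(\sigma^d-1)(G/F)|_\nu$. This is at most $|F|_\nu^2\,|(\sigma-1)(G/F)|_\nu=|\Delta(F,G)|_\nu$.
\end{proof}

\begin{thm}\label{outer}
For $\xi\in\{\alpha,\beta\}$, the function $\LL_\xi$ satisfies $(1)$ and $(2)$ of Theorem \ref{B} with $h=h_\xi$.
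\end{thm}
\begin{proof}
For $\nu=1$, (1) is part of Theorem \ref{central}. For $\nu<1$, it follows from Theorem \ref{main} and Lemma \ref{convex} (2), because $\tau$ is affine of slope $-p^n$ near $\nu$.

We prove (2). The disc $B$ does not contain $0$, so it lies in a circle $v_p(w)=\nu$. If $\nu\geqq1$, then $B$ is at a positive distance from $p\Zp$, and we apply part (2) of Theorem \ref{central}. If $\nu<1$ is not one of the $\nu_n$, then the whole circle carries $O(\log k)$ zeros by (1). So let $\nu=\nu_n$ with $n\geqq1$. Enlarging $B$, we may assume that its radius is $p^{-\vartheta}$ with $\vartheta$ rational and $\nu_n<\vartheta<1$. By (1), we may also assume that $k$ is large in terms of $n$. For a non-zero $G$ analytic on the open unit disc, Weierstrass preparation gives
\begin{equation}\label{drop}
\#\{\text{zeros in }B\}\leqq\frac{\ell(G,\nu_n)-\log_p|G|_B}{\vartheta-\nu_n}\leqq\#\{\text{zeros with }v_p(w)=\nu_n\}.
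\end{equation}

With $a,b$ as in \S\ref{fam}, put
$$H:=a\alpha^n\LL_\alpha+b\beta^n\LL_\beta,\qquad\Delta:=\Delta(\LL_\alpha,\LL_\beta),\qquad\Pi:=\prod_{j=0}^{r-2}\prod_\zeta(1+w-\zeta u^j),$$
where $\zeta$ runs over the primitive $p^n$-th roots of unity. By Lemmas \ref{hodge} (2) and \ref{mellin} (2), $\Pi$ divides both $H$ and $\sigma H$. Since
\begin{equation}\label{casorati}
b\beta^n\Delta=\LL_\alpha\,\sigma H-H\,\sigma\LL_\alpha,
\end{equation}
it also divides $\Delta$.

Let $I:=[\nu_{n+1},\min\{\nu_{n-1},1\}]$, and let $\nu'$ be the midpoint of $[\nu_{n+1},\nu_n]$. By Theorem \ref{main}, $\ell(\Delta,\nu)\leqq r\tau(\nu)+O(\log k)$ on $I$. By (1),
$$d^+(\LL_\beta,\nu')-d^+(\LL_\alpha,\nu')=p^n(h_\beta-h_\alpha)+O(\log k).$$
This is positive and $O(k)$, because $h_\beta-h_\alpha\geqq r/2$. So Lemma \ref{shift} gives $\ell(\Delta,\nu')\geqq r\tau(\nu')-O(\log k)$. The function $g(\nu):=(r-1)\tau(\nu)-\ell(\Pi,\nu)$ is affine on $I$, since its two terms have the same change of slope at $\nu_n$. We apply Lemma \ref{convex} (2) to $\ell(\Delta/\Pi,\nu)-g(\nu)$. It shows that $\Delta/\Pi$ has $O(\log k)$ zeros on the circle $v_p(w)=\nu_n$, and that
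$$\ell(\Delta,\nu_n)=\ell(\LL_\alpha,\nu_n)+\ell(\LL_\beta,\nu_n)+O(\log k).$$
By \eqref{drop}, $|\Delta/\Pi|_B\geqq k^{-O(1)}|\Delta/\Pi|_{\nu_n}$.

Now \eqref{casorati} gives $|b\beta^n|\,|\Delta|_B\leqq|\LL_\alpha|_B|H|_B$, and $|H/\Pi|_B\leqq|H/\Pi|_{\nu_n}$ by the maximum principle. Therefore
$$|\LL_\alpha|_B\geqq\frac{|b\beta^n|\,|\Delta/\Pi|_B}{|H/\Pi|_{\nu_n}}\geqq k^{-O(1)}\,|\LL_\alpha|_{\nu_n}\frac{|b\beta^n\LL_\beta|_{\nu_n}}{|H|_{\nu_n}}\geqq k^{-O(1)}|\LL_\alpha|_{\nu_n},$$
where the last step uses Theorem \ref{main} (2). By \eqref{drop}, $\LL_\alpha$ has $O(\log k)$ zeros in $B$. The same argument applies to $\LL_\beta$, using $-a\alpha^n\Delta=\LL_\beta\,\sigma H-H\,\sigma\LL_\beta$.
\end{proof}

\subsection{the case of modular forms}\label{modular}
We return to the setting of \S1. For $f\in\mathcal{F}$, let $V_f$ be the $p$-adic representation of $G_{\mathbb{Q}}$ on which an arithmetic Frobenius at $l\nmid Np$ has trace $a_l$. It is crystalline at $p$ with Hodge--Tate weights $\{0,k-1\}$, and $\varphi$ has eigenvalues $\alpha^{-1},\beta^{-1}$ on $\Dcr(V_f)$. Let $\Sigma$ be the set of primes dividing $Np$. Let $R$ be the universal ring for the deformations of $\overline{\rho}$ unramified outside $\Sigma$, with maximal ideal $\mathfrak{m}$ and universal representation $\mathbb{T}$. Each $f\in\mathcal{F}$ defines a point $x_f:R\to\overline{\mathbb{Q}}_p$ at which $\mathbb{T}$ specializes to $V_f$.

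We use the following two known results. We have removed a Tate twist from their statements, which does not change the Iwasawa cohomology. Note also that (a) and (b) are stable under duality.

\begin{thm}\label{zeta}
Let $\mathbf{z}(f):V_f\to\HIw(\mathbb{Z}[1/\Sigma],V_f)$ be Kato's zeta morphism for $f\in\mathcal{F}$.
\begin{itemize}
\item[(1)] Assume that $0<v_p(\alpha)<v_p(\beta)$. Let $v\in V_f$ have non-zero components in both eigenspaces of a complex conjugation, and let $y_f\in D(V_f)^{\psi=1}$ correspond to the localization at $p$ of $\mathbf{z}(f)(v)$. Restrict to $\Zp^\times$ the distribution with Amice transform $\lambda_\xi(y_f)$. Then its even and odd parts are non-zero constant multiples of those of $\mu_{f,\xi}$.
\item[(2)] There is an $R$-linear map $\mathbf{z}:\mathbb{T}\to\HIw(\mathbb{Z}[1/\Sigma],\mathbb{T})$ whose specialization at every $x_f$ is $\mathcal{E}_f\cdot\mathbf{z}(f)$. Here $\mathcal{E}_f$ is the product of the Euler factors of $f$ at the primes $l\mid N$. Each of these is a product of at most two terms $1-c\,\sigma_l^{-1}$, with $c$ a $p$-adic integer.
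\end{itemize}
\end{thm}
\begin{proof}
Part (1) is Theorems 12.5 and 16.6 of \cite{Ka04}, combined with the description of Perrin-Riou's map by $(\varphi,\Gamma)$-modules in \cite{Ber03}; see \S3 of \cite{LLZ10}. Part (2) is Theorem 1.1 of \cite{Na23}.
\end{proof}

\begin{lemma}\label{affinoid}
The points $x_f$ with $f\in\mathcal{F}$ lie in one affinoid subdomain of the generic fibre of $\mathrm{Spf}(R)$.
\end{lemma}
\begin{proof}
Let $Y$ be the modular curve over $\mathbb{Q}$ of full level $Np$, and let $M$ be the order of the image of $G_{\mathbb{Q}}$ in the automorphism group of $\mathrm{H}^1(Y_{\overline{\mathbb{Q}}},\mathbb{F}_p)$. Let $\mathbb{L}$ be the $(k-2)$-nd symmetric power of the relative $\mathrm{H}^1$ of the universal elliptic curve, with coefficients in $\Zp$. Put $H:=\mathrm{H}^1(Y_{\overline{\mathbb{Q}}},\mathbb{L})$. The sheaf $\mathbb{L}/p$ is constant, so $H/pH$ embeds into $\mathrm{H}^1(Y_{\overline{\mathbb{Q}}},\mathbb{F}_p)^{\oplus(k-1)}$. The dual of $V_f$ occurs in $H\otimes\overline{\mathbb{Q}}_p$. Hence every eigenvalue $c$ of an element $g\in G_{\mathbb{Q}}$ on $V_f$ satisfies $c^M\equiv1\bmod p$. It follows that $v_p(c-\zeta)\geqq1/M$ for some $M$-th root of unity $\zeta$, and then that $v_p(c-[\overline{c}])\geqq1/M$, where $[\overline{c}]$ is the Teichm\"uller lift of the reduction of $c$.

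Let $t_g$ be the sum of the Teichm\"uller lifts of the eigenvalues of $\overline{\rho}(g)$. Since $R$ is topologically generated by traces (\cite{Ca94}), $\mathfrak{m}$ is generated by $p$ and the elements $\mathrm{tr}(g\mid\mathbb{T})-t_g$. Thus $x_f$ lies in the affinoid on which all elements of $\mathfrak{m}$ have valuation at least $1/M$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $A$ be the affinoid algebra given by Lemma \ref{affinoid}, and let $V$ be the restriction of $\mathbb{T}\otimes_RA$ to $G_{\Qp}$. Let $v\in\mathbb{T}$ be the sum of generators of the two eigenspaces of a complex conjugation. By \S4.4 of \cite{KPX14}, the localization at $p$ of $\mathbf{z}(v)$ defines an element $y^{\mathrm{univ}}\in D^{\psi=1}$, compatibly with specialization. For $i\in\mathbb{Z}/(p-1)$, we apply the results above to
$$y:=\sum_{\zeta\in\mu_{p-1}}\zeta^i\sigma_\zeta^{-1}y^{\mathrm{univ}}.$$

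Let $f\in\mathcal{F}$ satisfy \eqref{slope}, and put $x:=x_f$. We order the roots so that $v_p(\alpha)=v_p(a_p)$. The series $\xi^{-1}(1+T)\varphi(\lambda_\xi(m_x))$ is the Amice transform of the restriction to $1+p\Zp$ of the distribution attached to $\lambda_\xi(y_x)$. By Theorem \ref{zeta}, $\Mel(\lambda_\xi(m_x))$ is therefore a non-zero constant times $\mathcal{E}_{f,i}\LL_{f,\xi,i}$, where $\mathcal{E}_{f,i}$ is the $i$-th branch of $\mathcal{E}_f$.

Each factor of $\mathcal{E}_{f,i}$ has the form $1-c(1+w)^{c_l}$, with $c$ integral and $c_l=-\log l/\log u\neq0$. It has at most $p^{v_p(c_l)}$ zeros in the open unit disc. So $\mathcal{E}_{f,i}$ is non-zero and has $O(1)$ zeros. For large $C$, \eqref{slope} forces $k\geqq4$. Then $\LL_{f,\xi,i}\neq0$, because it interpolates twisted $L$-values at $k-1$, where the Euler product converges absolutely. Hence $m_x\neq0$, and $x$ is $C$-admissible. The zeros of $\LL_\xi$ and of $\LL_{f,\xi,i}$ agree with $O(1)$ exceptions. Theorems \ref{central} and \ref{outer} now give the result, since there are finitely many $i$ and the shift $s\mapsto s-1$ does not affect the statements.
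\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
For (1), choose $n$ such that $p^n$ has the order of magnitude of $\sqrt{k/\log k}$. If a zero is within $p^{-n}$ of $\Zp$, its multiplicity is bounded by Theorem \ref{A} (3). Otherwise it is bounded by Theorem \ref{A} (2). For (2), apply Theorem \ref{B} (2) to the disc $v_p(1+w-\eta(u))\geqq1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Take $\xi=\alpha$ with $v_p(\alpha)=h$. For $j\in\mathcal{J}$, the interpolation formula of \cite{MTT86} reads
$$\LL_{f,\alpha,i}(u^j-1)=(1-p^j/\alpha)(1-\epsilon(p)p^{k-2-j}/\alpha)\,r_j(f).$$
The product of the first two factors has valuation $-\max\{0,h-j,h-(k-2-j)\}$. Let $Z$ now be the multiset of zeros of $\LL_{f,\alpha,i}(u^s-1)$ in $\mathcal{O}_{\Cp}$, and put $n:=n_k$. Lemma \ref{jensen} still holds for this $Z$, since we have removed only $O(1)$ zeros. For a constant $c_0$ independent of $j$, we get
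$$v_p(\LL_{f,\alpha,i}(u^j-1))=c_0+\sum_{s\in Z}v_p(s-j)\geqq c_0+S_n(j)\geqq c_0+\frac h{p-1}-O(\log k).$$
This proves the inequality with $c:=c_0+\frac h{p-1}$.

Since $p^n\geqq k$, each zero $s$ satisfies $v_p(s-j)\geqq n$ for at most one $j\in\mathcal{J}$. So the first inequality above is an equality with at most $\#Z\leqq\frac k{p+1}+O(\log k)$ exceptions. For each $s$ and each $l\geqq1$, the $j$ with $v_p(s-j)>l-1$ lie in one class modulo $p^l$. Hence $\sum_{j\in\mathcal{J}}\min\{n,v_p(s-j)\}\leqq\frac{\#\mathcal{J}}{p-1}+n$, and the mean of $S_n$ on $\mathcal{J}$ is at most $\frac h{p-1}+O(\log k)$. By Markov's inequality, $S_n(j)=\frac h{p-1}+O(\log k)$ with at most $\frac k{p^2-1}$ exceptions. The number of remaining $j$ is at least
$$\frac k{p-1}-\frac k{p+1}-\frac k{p^2-1}-O(\log k)=\frac k{p^2-1}-O(\log k).$$
This exceeds $k/p^2$ for large $k$, which we ensure by enlarging $C$.
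\end{proof}

\section*{List of notation}
The main symbols are grouped by the place where they are introduced.
\begin{itemize}
\item[\S1:] $\alpha$, $\beta$, $\xi$, $u$, $\omega$, $\mu_{f,\xi}$, $\LL_{f,\xi,i}$, $\mathcal{F}$, $\nu_n$, $r_j(f)$, $\mathcal{J}$.
\item[Notation:] $\Gamma$, $\sigma_a$, $\gamma$, $t$, $\nabla$, $q_n$, $\R_A^+$, $\R_A^{(n)}$, $\R_A$.
\item[\S2.1:] $|F|_\nu$, $\ell(F,\nu)$, $d^\pm(F,\nu)$, $\tau$, $W(F,G)$.
\item[\S2.2:] $\Mel$, $S$.
\item[\S2.3:] $A$, $V$, $D$, $y$, $m$, $n_0$, $e_j$, $\pi_j$, $r$, $h_\xi$, $\lambda_\xi$, $a$, $b$, $\kappa_n$.
\item[\S2.4:] $P$, $\widetilde{y}$, $F_\xi$, $\widetilde{F}_\xi$, $\LL_\xi$.
\item[\S3.1:] $Z$, $S_n(a)$, $\theta_n$, $n_k$.
\item[\S3.2:] $\sigma$, $\Delta(F,G)$.
\item[\S3.3:] $V_f$, $R$, $\mathbb{T}$, $x_f$, $\mathbf{z}$.
\end{itemize}

\end{document}
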